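\documentclass[10pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\A}{\mathbf A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cc}{\mathbf c}
\newcommand{\pp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\bE}{\mathbb E}
\newcommand{\bL}{\mathbb L}
\newcommand{\bU}{\mathbb U}
\newcommand{\Ss}{\mathscr S}
\newcommand{\Yb}{\overline Y}
\newcommand{\Sel}{\mathrm{Sel}_{\mathrm{BK}}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\dR}{\mathrm{dR}}
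\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\res}{\mathrm{res}}

\begin{document}

\title{Diagonal cycles and anticyclotomic Selmer groups without ordinarity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a newform of weight $2r$, and $\chi$ an anticyclotomic Hecke character of an imaginary quadratic field $K$, of infinity type $(-j,j)$ with $j\geq r$. Castella and Do used diagonal cycles to study the Bloch--Kato Selmer group of $V_{f,\chi}$ at split ordinary primes. We show that, for every prime $p$, a nonzero diagonal class spans this Selmer group.

When $p$ does not divide the level, we also show that a nonzero diagonal class exists for all but finitely many $\chi$ of root number $-1$, either in an anticyclotomic tower or with bounded conductor. For these $\chi$ the Selmer group is therefore a line generated by the class of an algebraic cycle. The prime $p$ may be non-ordinary, Eisenstein, inert or ramified in $K$, or equal to $2$. We assume only that $f$ does not have CM by $K$.
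\end{abstract}

\maketitle

\section{Introduction}

Let $f=\sum a_nq^n\in S_{2r}(\Gamma_0(N))$ be a newform, $K$ an imaginary quadratic field, and $p$ a prime. Let $\chi$ be a Hecke character of $K$, trivial on $\A_\Q^\times$, of infinity type $(-j,j)$. We study the conjugate self-dual $G_K$-representation
\[
V_{f,\chi}=V_f(r)\otimes\chi^{-1},
\]
with coefficients in a finite extension $L$ of $\Q_p$. Throughout the paper we assume that
\[
j\geq r,\qquad\text{and $f$ does not have CM by $K$.}
\]

Suppose that the sign $\epsilon(f,\chi)$ of $L(f/K,\chi,s)$ is $-1$. The conjectures of Beilinson--Bloch and Bloch--Kato then call for an algebraic cycle with nonzero class in $\Sel(K,V_{f,\chi})$, and for most $\chi$ this class should be a generator. There are no Heegner cycles in the range $j\geq r$. Castella--Do \cite{CD} discovered that diagonal cycles can take their place. They proved that the Selmer group is nonzero, and that it is a line if their class is nonzero, when $p$ is split and ordinary and several further conditions hold.

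In this paper we bound the Selmer group by diagonal cycles at every prime $p$, and we prove that the cycles are almost always nontrivial at every prime $p\nmid N$.

\subsection{Main results}

Fix embeddings of $\overline\Q$ in $\mathbf C$ and $\overline\Q_p$, and let $\pp$ be the resulting prime of $K$ above $p$. Write $\cO$ for the ring of integers of $L$, $\mathfrak P$ for its maximal ideal, $\cc$ for complex conjugation, and $\mathbf N$ for the norm character.

\subsubsection{The classes}

Choose Hecke characters $\psi_1,\psi_2$ of infinity type $(-j,0)$ with
\begin{equation}\label{eq:pair}
\psi_1\psi_2=\chi\mathbf N^j.
\end{equation}
The triple $(f,\theta_{\psi_1},\theta_{\psi_2})$ has balanced weights $(2r,j+1,j+1)$. For each choice of test vectors, its generalized Gross--Kudla--Schoen cycle gives a class in $\Sel(K,V_{f,\chi})$; see \S\ref{sec:prelim}. We call this a \emph{diagonal class} if
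\begin{equation}\label{eq:aux}\tag{aux}
\text{$\psi_1/\psi_1^\cc$ mod $\mathfrak P$ is ramified at some prime $\mathfrak v\nmid pN$ at which $\chi$ is unramified.}
\end{equation}
This is a condition on the auxiliary characters only, and it can be met for all $f$, $\chi$ and $p$.

\subsubsection{The bound on the Selmer group}

\begin{thmx}\label{thmA}
Let $p$ be any prime. If $\kappa$ is a nonzero diagonal class, then
\[
\Sel(K,V_{f,\chi})=L\cdot\kappa .
\]
\end{thmx}

\subsubsection{Nonvanishing}

Fix an integer $c\geq1$. Let $\mathfrak X$ be one of the following sets of characters $\chi$:
\begin{itemize}
\item[(I)] those with a fixed $j\geq r$ and conductor dividing $c\ell^\infty$, where $\ell$ is any fixed prime;
\item[(II)] those with conductor dividing $c$ and arbitrary $j\geq r$.
\end{itemize}
No coprimality is required between $N$, $c$, $\ell$ and the discriminant $D_K$.

\begin{thmx}\label{thmB}
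Let $p$ be any prime not dividing $N$. For all but finitely many $\chi\in\mathfrak X$ with $\epsilon(f,\chi)=-1$, there is a diagonal class with nonzero restriction to $H^1(K_\pp,V_{f,\chi})$.
\end{thmx}

This is the analogue for diagonal cycles of Mazur's conjecture on Heegner points. It is deduced from a criterion that applies to each individual $\chi$ (Theorem~\ref{thm:criterion}).

\subsubsection{Applications to the Bloch--Kato conjecture in rank $1$}

\begin{corx}\label{corC}
Let $p$ be any prime not dividing $N$.
\begin{itemize}
\item[(i)] For all but finitely many $\chi\in\mathfrak X$ with $\epsilon(f,\chi)=-1$, the group $\Sel(K,V_{f,\chi})$ is one-dimensional and is spanned by a diagonal class.
\item[(ii)] If $p$ splits in $K$, then $\Sel(K,V_{f,\chi})\neq0$ for every $\chi$ with $\epsilon(f,\chi)=-1$.
\end{itemize}
\end{corx}

In particular the predicted nontorsion cycle exists for almost all such $\chi\in\mathfrak X$, whether or not $f$ is known to have an ordinary prime.

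We do not prove Theorem~\ref{thmB} for $p\mid N$. Our argument detects the classes on the ordinary locus, which does not see forms that are supercuspidal at $p$. Nor do we relate the nonvanishing of the classes to that of $L'(f/K,\chi,r)$.

\subsection{Relation to previous works}

The closest result is \cite[Thm.~B]{CD}, whose class is obtained by $p$-adic interpolation of diagonal cycles. It assumes that $p\nmid 6Nh_K$ splits in $K$, that $p>2r-2$, and that $f$ is non-CM and ordinary, with absolutely irreducible and $p$-distinguished residual representation. It also places conditions on $N$, $D_K$ and the conductor of $\chi$. Theorem~\ref{thmA} and Corollary~\ref{corC}(ii) are the counterparts of its two assertions. Marannino \cite{Mar} obtained a rank one criterion at inert primes in terms of the ordinary theta element. He assumes, among other things, big image, $N$ squarefree, $p\nmid h_K$ and $p>\max\{2r-2,j+1\}$. Related Euler systems are constructed in \cite{LS} and \cite{ABCL}.

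The construction in Part~\ref{part:ES} follows \cite{CD}, and we build only the tame classes that we need. The multiplicity one theorem used there through \cite{LLZ} is replaced by an argument with minors. Kolyvagin's method with split primes is due to Jetchev--Nekov\'a\v r--Skinner; we give a direct proof in our case. The idea of avoiding unipotent elements by working near the identity is taken from Burungale--Sangiovanni Vincentelli \cite{BS}.

The nontriviality of the classes in \cite{CD} and \cite{Mar} comes from ordinary triple product $p$-adic $L$-functions. Part~\ref{part:NV} takes a different route. We show that vanishing at $\pp$ forces a certain $q$-series to be exact. This is a variant of the formulas of Darmon--Rotger \cite{DR} and Bertolini--Seveso--Venerucci \cite{BSV}, and it allows the theta series to have any level at $p$. We then recognize that $q$-series as the Hecke series of an overconvergent form on a definite quaternion algebra. The resulting toric periods are treated by the method of Vatsal \cite{Vat} and Cornut--Vatsal \cite{CV}; see also \cite{AN}.

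\part{The Euler system}\label{part:ES}

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}

We enlarge $L$ whenever convenient, and put $k=2r-2$. A Hecke character $\psi$ of infinity type $(-a,-b)$ is viewed on the finite ideles, so that $\psi(x)=x^a\bar x^b$ for $x\in K^\times$. Its $p$-adic avatar is $\hat\psi(t)=\psi(t)t_p^{-a}\bar t_p^{-b}$. The corresponding Galois character, under geometric reciprocity, is again written $\psi$. A geometric Frobenius at $v\nmid Np$ has trace $a_v$ on $V_f$.

Write $V=V_{f,\chi}$. It is absolutely irreducible, and is not isomorphic to $V^\cc=V_f(r)\otimes\chi\cong V^*(1)$. By the theorems of Deligne, Carayol and Saito, it is pure of weight $-1$ at every finite place. Hence $H^1(K_v,V)=0$ for $v\nmid p$, and $H^1_f(K_v,V)=H^1_g(K_v,V)$ for $v\mid p$.

\subsection{Diagonal classes}

Let $(\psi_1,\psi_2)$ satisfy \eqref{eq:pair}. The nebentypes of $\theta_{\psi_1}$ and $\theta_{\psi_2}$ are then inverse to each other. Let $M$ be a multiple of the three levels whose prime-to-$p$ part is at least $5$. Put $Y=Y_1(M)$ and $\Yb=Y_{\overline\Q}$. Let $\Ss_m$ be the $m$-th symmetric power of the relative $H^1$ of the universal elliptic curve, and define sheaves on $Y_K$ by
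\[
\bA_i=\Ss_{j-1}\otimes\psi_i^{-1},\qquad \bL=\Ss_k(r)\otimes\chi^{-1}.
\]
The transvectant of order $j-r$ gives a map $\pr:\bA_1\otimes\bA_2\to\bL$.

The $\theta_{\psi_i}$-eigenspace of $H^1(\Yb,\Ss_{j-1})$ is a sum of copies of $\mathrm{Ind}_K^\Q\psi_i$, one for each oldform of level $M$. So $\dim H^1(\Yb,\bA_i)^{G_K}$ is the number of these oldforms. Take $b_i\in H^1(\Yb,\bA_i)^{G_K}$ and lift it to $H^1(Y_K,\bA_i)$. Let $\lambda:H^1(\Yb,\Ss_k)\to V_f$ be a $G_\Q$-map factoring through the projection to the $f$-eigenspace. As $Y$ is affine, there is an edge map $H^2(Y_K,\bL)\to H^1(K,H^1(\Yb,\bL))$, and we set
\[
\kappa(b_1,b_2,\lambda)=\lambda\bigl(\pr(b_1\cup b_2)\bigr)\in H^1(K,V).
\]
The lifts are unique if $j>1$. If $j=1$, changing them alters the cup product only in the $\theta_{\psi_i}$-eigenspaces, which $\lambda$ kills. By the projection formula, $\kappa(b_1,b_2,\lambda)$ is, up to a constant, the class of the generalized Gross--Kudla--Schoen cycle \cite{DR}, \cite[\S3]{BSV}, paired with $b_1\otimes b_2$ and projected by $\lambda$.

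\subsection{Local conditions}

Let $E/\Q_p$ be finite. We use two results on $p$-adic local systems on $Y_E$. First, such a system is de Rham as soon as one of its stalks is \cite{LZ}. Second, the geometric cohomology of a de Rham local system, with compact support along any part of the boundary, is de Rham. It is computed, functorially and with its filtration, by the associated logarithmic de Rham complex \cite{DLLZ,LLZhu}.

\begin{lem}\label{lem:univ}
Let $\bB$ be a de Rham local system on $Y_E$. There is a de Rham extension
\[
0\to\bB\to\bU\to Z\to0,
\]
with $Z$ a representation of $G_E$, whose connecting map $Z\to H^1(\Yb,\bB)$ is surjective. Moreover, if $K\subset E$, then $b_1$ is the class of a de Rham extension $0\to\bA_1\to\bE\to L\to0$ on $Y_E$.
\end{lem}

\begin{proof}
Choose $y\in Y(E)$; such points exist near a rational cusp. Let $Z$ be the space of continuous $1$-cocycles of $\pi_1(\Yb,y)$ in $\bB_y$. This is the relative cohomology $H^1(\Yb,y;\bB)$, so it is de Rham. Put $\bU_y=\bB_y\oplus Z$ as a $G_E$-module, and let $\gamma\in\pi_1(\Yb,y)$ act by $(x,z)\mapsto(\gamma x+z(\gamma),z)$. This defines $\bU$, which is de Rham because $\bU_y$ is.

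Now take $\bB=\bA_1$. If $j=1$, then $Z=H^1(\Yb,\bA_1)$ and we pull $\bU$ back along $b_1$. If $j>1$, then $b_1$ defines a unique extension $\bE$, and $x\mapsto(\gamma\mapsto\gamma x-x)$ embeds $\bE_y$ in $Z$.
\end{proof}

Pushing $\bE\otimes\bA_2$ out along $\pr$ gives a de Rham extension
\begin{equation}\label{eq:B}
0\to\bL\to\bB\to\bA_2\to0 .
\end{equation}
Consider the exact sequence $H^1(\Yb,\bL)\to H^1(\Yb,\bB)\to H^1(\Yb,\bA_2)\to0$. Pulling it back along $b_2$ and pushing it out along $\lambda$ gives an extension of $L$ by $V$, whose class is $\pm\kappa(b_1,b_2,\lambda)|_{G_E}$. This extension is de Rham. Therefore
\begin{equation}\label{eq:inSel}
\kappa(b_1,b_2,\lambda)\in\Sel(K,V).
\end{equation}

\section{Norm relations and the rank one theorem}

Fix a diagonal class $\kappa=\kappa(b_1,b_2,\lambda)$. In this section the sheaves have coefficients in $\cO$. Let $T\subset V$ and $T^\cc\subset V^\cc$ come from a $G_\Q$-stable lattice in $V_f$, and scale $b_i$, $\pr$ and $\lambda$ to be integral.

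\subsection{Construction and tame norm relations}

Let $S$ be a finite $\cc$-stable set of primes of $K$ that contains those above $p$, generates the class group, and omits the prime $\mathfrak v$ of \eqref{eq:aux}. Put
\[
\Omega_n=K\bigl(\mu_{p^n},(\cO_{K,S}^\times)^{1/p^n}\bigr),\qquad \Omega=\textstyle\bigcup_n\Omega_n .
\]
Let $\mathcal L_n$ be the set of primes $\ell=\fl\bar\fl$, prime to $M$ and $S$, that split completely in $\Omega_n$ and satisfy $\psi_i(\fl)\not\equiv\psi_i(\bar\fl)\pmod{\mathfrak P}$ for $i=1,2$. Let $\Delta_\ell$ be the quotient of $(\Z/\ell)^\times$ of order $p^n$.

The ray class group of conductor $\fl$, modulo the primes in $S$, is $(\cO_K/\fl)^\times/\cO_{K,S}^\times$. So there is a character $\nu_\fl:G_K\to\Delta_\ell$ with $\nu_\fl((x))=x\bmod\fl$ which is totally ramified at $\fl$, unramified elsewhere, and split at $S$. Define $\nu_{\bar\fl}$ in the same way. For a squarefree product $m$ of primes in $\mathcal L_n$, put
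\[
R_m=\cO\Bigl[\prod_{\ell\mid m}\Delta_\ell\Bigr],\qquad
\nu_1=\prod_{\ell\mid m}\nu_\fl,\qquad
\nu_2=\prod_{\ell\mid m}\nu_{\bar\fl}^{-1},\qquad \nu=\nu_1\nu_2 .
\]

\begin{prop}\label{prop:ES}
There is a nonzero $C\in\cO$ with the following property. For all $n$ and $m$ as above, there are classes $z_{m'}\in H^1(K,T\otimes R_{m'}(\nu^{-1}))$ for $m'\mid m$, unramified outside $Mpm'$, such that:
\begin{itemize}
\item[(a)] $z_1=C\kappa$;
\item[(b)] if $m'\ell\mid m$, the image of $z_{m'\ell}$ under $R_{m'\ell}\to R_{m'}$ is congruent modulo $p^n$ to
\[
(a_\ell-x-x^{-1})\,z_{m'},\qquad x=\chi\nu(\fl)\in R_{m'};
\]
\item[(c)] for $v\mid p$, the restriction of $z_m$ lies in $H^1_f(K_v,T)\otimes R_m$.
\end{itemize}
\end{prop}

\begin{proof}
We first deform $b_1$. Let $Y_m$ be the curve of level $\Gamma_1(M)\cap\Gamma_0(m)$. Let $\mathcal R$ be the rank one $R_m$-local system on $Y_m$ whose specialization at a character $\eta$ gives the forms with nebentype $\eta$ at $m$. Let $\mathcal H_m$ be the localization of $H^1(\Yb_m,\bA_1\otimes\mathcal R)(\nu_1^{-1})$ at the maximal ideal of the Hecke algebra defined by $\theta_{\psi_1}$ and by $U_\ell\equiv\psi_1(\bar\fl)$ for $\ell\mid m$.

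By \eqref{eq:aux} this ideal is not Eisenstein, so the localized cohomology is concentrated in degree one, also modulo $\mathfrak P$. Hence $\mathcal H_m$ is free over $R_m$, its formation commutes with base change, and its $G_K$-invariants lift uniquely to the localized cohomology of $Y_{m,K}$.

For $\ell\mid m$ we also have the usual Taylor--Wiles isomorphism
\begin{equation}\label{eq:TW}
\pi_1^*-\ell^{-j}\pi_2^*B_\ell:\ \mathcal H_{m/\ell}\xrightarrow{\ \sim\ }\mathcal H_m\otimes_{R_m}R_{m/\ell}.
\end{equation}
Here $\pi_1,\pi_2$ are the degeneracy maps, and $B_\ell$ is the root of the Hecke polynomial congruent to $\psi_1(\fl)$. Indeed, $\ell\equiv1$ and $\psi_1(\fl)\not\equiv\psi_1(\bar\fl)$ modulo $\mathfrak P$. So no $\ell$-new form contributes to the target, and the composite of \eqref{eq:TW} with $\pi_{1*}$ is invertible. In particular $\mathcal H_m\otimes_{R_m}\cO\cong\mathcal H_1$.

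Let $s=\mathrm{rank}\,\mathcal H_1$ and $d=\mathrm{rank}\,\mathcal H_1^{G_K}$. Lift a fixed basis of $\mathcal H_1$ to $\mathcal H_m$, and stack the matrices of $\gamma-1$, for all $\gamma\in G_K$, into one matrix with $s$ columns. At a character $\eta$ of $\prod\Delta_\ell$ its kernel has dimension at least $d$, because of the suitably stabilized oldforms of $\theta_{\psi_1\cdot\eta\nu_1}$. Since $R_m$ is reduced, all its minors of size $s-d+1$ vanish.

Fix a minor of size $s-d$ that is nonzero for $m=1$. Cramer's rule applied to this minor gives $d$ elements of $\mathcal H_m^{G_K}$. Their images in $\mathcal H_1^{G_K}$ span a submodule of finite index, which does not depend on $n$ or $m$. Thus a fixed nonzero multiple of $b_1$ lifts to some $b_{1,m}\in\mathcal H_m^{G_K}$. Through \eqref{eq:TW} it determines $b_{1,m'}$ for all $m'\mid m$.

Deform $b_2$ in the same way, using $\mathcal R^{-1}$ and $\nu_2$ and exchanging $\fl$ with $\bar\fl$. Note that $\psi_2/\psi_2^\cc=\chi^2\psi_1^\cc/\psi_1$ also satisfies \eqref{eq:aux}. Define $z_{m'}$ by pushing $\pr(b_{1,m'}\cup b_{2,m'})$ forward to $Y$ along $\pi_2$ at each prime dividing $m'$, and applying $\lambda$. Then (a) holds.

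Each specialization of $z_m$ is a class of the kind in \eqref{eq:inSel}, for a twist of $\chi$. Since $\nu$ is split at $v\mid p$ and $H^1(K_v,T)/H^1_f(K_v,T)$ is torsion-free, (c) follows.

For (b), the operator $T_\ell=\pi_{2*}\pi_1^*$ acts on $b_{i,m'}$ by $\alpha_i+\beta_i$, where
\[
\alpha_1=\psi_1\nu_1(\bar\fl),\quad\beta_1=\psi_1\nu_1(\fl),\quad
\alpha_2=\psi_2\nu_2(\fl),\quad\beta_2=\psi_2\nu_2(\bar\fl).
\]
Expand the cup product using \eqref{eq:TW} and the projection formula. Modulo $\ell-1$, the image of $z_{m'\ell}$ is $z_{m'}$ times
\[
a_\ell-\beta_1(\alpha_2+\beta_2)-\beta_2(\alpha_1+\beta_1)+2\beta_1\beta_2
=a_\ell-\beta_1\alpha_2-\alpha_1\beta_2\equiv a_\ell-x-x^{-1}.\qedhere
\]
\end{proof}

\subsection{Galois images}

Let $F$ be the extension of $\Omega$ cut out by $V_f$ and the four characters $\psi_i,\psi_i^\cc$.

\begin{lem}\label{lem:image}
We have $H^1(F/K,V)=H^1(F/K,V^\cc)=0$. There is an element $g\in G_\Omega$, in the kernel of the four characters, which acts on $T$ as $\exp X$ with
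\[
X\in p^2\mathrm{End}(T),\qquad \mathrm{tr}\,X=0,\qquad \det X\neq0 .
\]
\end{lem}

\begin{proof}
The field $F$ is the compositum of three extensions of $K(\mu_{p^\infty})$. Consider the Lie algebras of their Galois groups as $G_\Q$-modules. That of $\Omega$ has weight $-2$. That of the field cut out by the characters is $\Q_p(\epsilon_K)$, where $\epsilon_K$ is the quadratic character of $K$. The Lie algebra $\mathfrak g$ coming from $V_f$ lies in $\mathrm{ad}^0V_f$, so it has weight $0$. It does not involve $\epsilon_K$, because $f$ has no CM by $K$.

No two of these have a common constituent. So $\Gal(F/K(\mu_{p^\infty}))$ is open in the product of the three groups. An element of the second factor on which $\chi\neq1$ is central in $\Gal(F/K)$, which proves the vanishing.

Finally $\mathfrak g\neq0$, since $V_f$ has odd weight. By Engel's theorem and the irreducibility of $V_f$, it contains an element that is not nilpotent. This gives $g$.
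\end{proof}

\subsection{Proof of Theorem~\ref{thmA}}

Suppose that $s\in\Sel(K,V)$ is not a multiple of $\kappa$. Represent $\kappa$ and a multiple of $s$ by cocycles in $T$, and let $\kappa^\cc,s^\cc$ be the conjugate cocycles in $T^\cc$. Fix a nonzero invariant pairing $\langle\,,\rangle:T\times T^\cc\to\cO(1)$, and put
\[
Q_\pm(h)=\langle X\kappa(h),s^\cc(h)\rangle\pm\langle s(h),X\kappa^\cc(h)\rangle .
\]

\emph{Choice of two primes.} By \eqref{eq:aux} there is an inertia element $h_0$ at $\mathfrak v$ with $\psi_i(h_0)\not\equiv\psi_i^\cc(h_0)$ for $i=1,2$. It acts trivially on $\Omega$, $V$ and $V^\cc$. By Lemma~\ref{lem:image}, the image of $G_F$ under $(\kappa,s,\kappa^\cc,s^\cc)$ spans $V^2\oplus(V^\cc)^2$. Being a subgroup, this image is Zariski dense. So we can fix $h\in h_0G_F$ with
\begin{equation}\label{eq:Q}
Q_+(h)Q_-(h)\neq0 .
\end{equation}

Let $a$ be large and $n=2a+1$. By Chebotarev's theorem, choose $\ell'\in\mathcal L_n$ with Frobenius at $\fl'$ close to $h_0g$. Then, modulo $p^n$,
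\[
\chi(\fl')\equiv1,\qquad a_{\ell'}-2\equiv C':=\mathrm{tr}(\exp X)-2\neq0 .
\]

Next choose $\ell\in\mathcal L_n$ with a Frobenius element $\Fr$ at $\fl$ close to $hg^{p^a}\tau$. Here $\tau$ is an inertia element at $\fl'$, taken so that $(\nu_{\fl'}/\nu_{\bar\fl'})(\Fr)$ generates $\Delta_{\ell'}$. Changing $\Fr$ by inertia, we may assume that $(\nu_\fl/\nu_{\bar\fl})(\Fr)=1$. Let $\sigma$ generate the tame inertia at $\fl$.

On $T/p^{2a}$ and $T^\cc/p^{2a}$, the element $\Fr$ acts as $u=1+e$, where $e=p^aX$. Thus $e^2=0$ and $a_\ell\equiv2$. Since $1+g+\dots+g^{p^a-1}\equiv0\pmod{p^a}$, each of the four cocycles takes the same value at $\Fr$ as at $h$, modulo $p^a$.

\emph{The derivative class.} Let $A=(\cO/p^{2a})[t,t']/(t^2,t'^3)$. Define $R_{\ell\ell'}\to A$ by $\nu^{-1}(\sigma)\mapsto1+t$ and $\nu^{-1}(\Fr)\mapsto1+t'$, and let $z$ be the image of $z_{\ell\ell'}$. The factor at $\ell$ in Proposition~\ref{prop:ES}(b) becomes $2-(1+t')-(1+t')^{-1}=-t'^2$. So $z$ is represented by a cocycle of the form
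\[
z=t'^2\kappa_1+t\,(y_0+t'y_1+t'^2y_2),\qquad \kappa_1=-CC'\kappa .
\]
Reducing modulo $t'$ shows that $y_0$ is a cocycle with values in $T/p^{2a}$.

Since $\ell\equiv1\pmod{p^n}$, the cocycle relation gives $(\Fr-1)z(\sigma)=(\sigma-1)z(\Fr)$. Comparing coefficients of $t$, $tt'$ and $tt'^2$, we get
\[
ey_0(\sigma)=0,\qquad ey_1(\sigma)+uy_0(\sigma)=0,\qquad ey_2(\sigma)+uy_1(\sigma)=\kappa_1(\Fr).
\]
Multiplying the last equation by $e$ and using the second, we find
\[
y_0(\sigma)=-e\,\kappa_1(\Fr).
\]
Conjugation inverts $\nu$, so the same computation gives $y_0^\cc(\sigma)=e\,\kappa_1^\cc(\Fr)$.

\emph{Global duality.} We have $\sum_v\mathrm{inv}_v(y_0\cup s^\cc)=0$. The terms with $v\nmid Mp\ell\ell'$ vanish, and so do those with $v\mid p$, by Proposition~\ref{prop:ES}(c). For $v\mid M$ prime to $p$, the group $H^1(K_v,T^\cc)$ is finite. For $v\mid\ell'$ it is killed by $C'$. So these terms are killed by a nonzero constant independent of $a$.

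The term at $\fl$ is a unit times $\langle y_0(\sigma),s^\cc(\Fr)\rangle$. Conjugating by $\cc$, we see that the term at $\bar\fl$ is the same unit times $\pm\langle s(\Fr),y_0^\cc(\sigma)\rangle$. Hence, for one choice of sign,
\[
C''p^aQ_\pm(h)\equiv0\pmod{p^{2a}},
\]
with $C''\neq0$ independent of $a$. For large $a$ this contradicts \eqref{eq:Q}. \qed

\part{Nonvanishing}\label{part:NV}

From now on $p\nmid N$. Fix a root $\alpha$ of $X^2-a_pX+p^{k+1}$ with $v_p(\alpha)\leq r-\frac12$. Thus $v_p(\alpha)<k+1$, and the complex absolute value of $\alpha$ is $p^{r-1/2}$.

\section{A reciprocity law on the Tate curve}

Let $\cK=\cO((q))^\wedge[1/p]$, with $p$-adic completion, and let $\partial=q\,d/dq$. The operators $U_p$ and $T_v$ act on $\cK$ by the formulas for weight $2r$ and trivial character. They preserve $\partial^{k+1}\cK$.

Writing $[w^i]$ for a Taylor coefficient, define a homogeneous polynomial of degree $r-1$ by
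\begin{equation}\label{eq:P}
\begin{aligned}
P(A,B)&=[w^{r-1}]\,(1+Aw)^{j+r-1}(1-Bw)^{r-1-j}\\
&=\sum_{i=0}^{r-1}\binom{r-1+i}{i}\binom{j-1-i}{r-1-i}A^i(A+B)^{r-1-i}.
\end{aligned}
\end{equation}
The second expression is $[z^{r-1}](1-Az)^{-r}(1-(A+B)z)^{r-1-j}$. It equals the first by the substitution $z=w/(1+Aw)$ in the residue. For $q$-series without constant term that are killed by a power of $U_p$, put
\[
\Bigl[\sum_A c_Aq^A,\ \sum_B c'_Bq^B\Bigr]=\sum_{A,B}c_Ac'_B\,A^{-j}P(A,B)\,q^{A+B}\in\cK .
\]

\begin{prop}\label{prop:ERL}
Let $(\psi_1,\psi_2)$ satisfy \eqref{eq:pair}. For $i=1,2$, let $\vartheta_i\in S_{j+1}(\Gamma_1(M))$ lie in the $\theta_{\psi_i}$-eigenspace and be killed by a power of $U_p$. Suppose that all the classes $\kappa(b_1,b_2,\lambda)$ of level $M$ vanish at $\pp$. Then
\[
Q(U_p)\,\mathbf t\,[\vartheta_1,\vartheta_2]\in\partial^{k+1}\cK
\]
for some $Q\in L[X]$ with $Q(\alpha)\neq0$, and some polynomial $\mathbf t$ in the $T_v$, $v\nmid Mp$, with $\mathbf tf=f$.
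\end{prop}

\begin{proof}
Take a finite extension $E$ of $K_\pp(\mu_M)$, and let $\bE$, $\bB$, $\bU$, $Z$ be as in Lemma~\ref{lem:univ} and \eqref{eq:B}. Enlarge $E$ so that the $\psi_i$ are crystalline and $Z$ and $H^1(\Yb,\bL)$ are semistable. Then enlarge $L$ to contain $E$.

We write $D(\cdot)$ for the component of $D_\dR(\cdot)$ at the inclusion $E\subset L$. Let $p^d$ be the order of the residue field of $E$. The $d$-th power $\Phi$ of the crystalline Frobenius acts linearly on $D$ of a semistable representation of $G_E$.

\emph{Step 1: the Hodge filtration.} The filtration of $D(\bA_i)$ jumps at $-j,\dots,-1$, and that of $D(V)$ jumps at $-j-r$ and $r-1-j$. So
\[
\Fil^0D(\bA_i)=0,\qquad \Fil^0D(V)=0 .
\]
The comparison isomorphism embeds $H^1(\Yb,\bA_i)^{G_K}$ in $\Fil^0H^1_\dR(Y,D(\bA_i))\cong M_{j+1}(\Gamma_1(M))$. By a dimension count, the image is the $\theta_{\psi_i}$-eigenspace. Take for $b_i$ the class corresponding to $\vartheta_i$.

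The section $1$ has a unique lift $\mathbf e$ to $\Fil^0D(\bE)$, and $\nabla\mathbf e=\vartheta_1$. The form $\mathbf e\otimes\vartheta_2$ defines a class $\tilde b\in\Fil^0H^1_\dR(Y,D(\bB))$ lifting $b_2$. Let $b'$ be its component in the generalized $1$-eigenspace of $\Phi$. Since $b_2$ is fixed by $\Phi$, the difference $\tilde b-b'$ is the image of a class
\[
\xi\in H^1_\dR(Y,D(\bL)).
\]

By hypothesis, for each $\lambda$ the extension of $L$ by $V$ described after \eqref{eq:B} splits. As $\Fil^0D(V)=0$, the image of $\tilde b$ in it is the splitting vector, which is fixed by $\Phi$. Hence $\lambda(\xi)=0$. Thus \emph{the $f$-component of $\xi$ is zero.}

\emph{Step 2: Frobenius structures.} Let $\mathfrak W$ be the Igusa curve over $\cO_E$. It is the smooth formal scheme classifying ordinary elliptic curves with an embedding of $\mu_M$, and its generic fibre is an affinoid in $Y_E$. At each classical point of this affinoid, the stalks of $\bE$, $\bB$ and $\bU$ are de Rham and are successive extensions of semistable representations. They are therefore semistable \cite{Ber}.

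The theorem of Guo--Yang \cite{GY} says that a local system on the generic fibre of a semistable formal scheme is semistable if its stalks at all classical points are. So the connections attached to our local systems underlie $F$-isocrystals on the special fibre of $\mathfrak W$, compatibly with morphisms and tensor products.

Pull them back along the Tate curve, with Frobenius lift $q\mapsto q^p$. We obtain $\cK$-modules $D_\cK(\cdot)$ with a connection $\nabla$ and a horizontal Frobenius $\Phi$. Write $H^1_\nabla$ for the cokernel of $\nabla$.

The restriction map
\[
\res:H^1_\dR(Y,D(\bB))\to H^1_\nabla(D_\cK(\bB))
\]
commutes with $\Phi$. To see this, precompose it with the $\Phi$-equivariant surjection $D(Z)\to H^1_\dR(Y,D(\bB))$. The composite is the connecting map of the extension $D_\cK(\bU)$, which commutes with $\Phi$.

\emph{Step 3: a splitting.} The de Rham cohomology of the Tate curve has a basis $\omega,\eta$ with
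\[
\nabla\omega=\eta\,\frac{dq}q,\qquad\nabla\eta=0,\qquad\varphi\omega=p\omega,\qquad\varphi\eta=\eta .
\]
Put $e_i=\omega^i\eta^{m-i}$ in the $m$-th symmetric power. Since $\vartheta_1$ is killed by a power of $U_p$, it has the primitive
\[
F_0=\sum_{i=0}^{j-1}(-1)^{j-1-i}\frac{(j-1)!}{i!}\,\partial^{\,i-j}\vartheta_1\cdot e_i\ \in D_\cK(\bA_1).
\]
So $1$ has horizontal lifts to $D_\cK(\bE)$, and they form a torsor under $Le_0$. On $Le_0$ the operator $\Phi$ acts by a Weil number of weight $-j\neq0$. Hence exactly one horizontal lift $\mathbf e'$ is fixed by $\Phi$, and $\mathbf e-\mathbf e'=F_0+c_0e_0$ for some $c_0\in L$.

The lift $\mathbf e'$ defines a retraction $D_\cK(\bB)\to D_\cK(\bL)$ commuting with $\nabla$ and $\Phi$. Applying it to $\res(b')$, we conclude that
\begin{equation}\label{eq:killed}
\pr\bigl((F_0+c_0e_0)\otimes\vartheta_2\bigr)-\res(\xi)\ \in H^1_\nabla(D_\cK(\bL))
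\end{equation}
is killed by a power of $\Phi-1$.

\emph{Step 4: $q$-expansions.} Modulo exact forms, and omitting $dq/q$, we have
\[
Ae_l\equiv(-1)^{k-l}\frac{l!}{k!}\,\partial^{k-l}A\cdot e_k .
\]
Taking the coefficient of $e_k$ identifies $H^1_\nabla(D_\cK(\bL))$ with $\cK/\partial^{k+1}\cK$. Up to a constant, $\pr(e_i\otimes e_{j-1})$ equals $\frac{(j-1-i)!}{(r-1-i)!}e_{i+r-1}$ for $i\leq r-1$, and it is zero for $i\geq r$. So $\pr(F_0\otimes\vartheta_2)$ is a nonzero multiple of
\[
\sum_{i=0}^{r-1}\frac{(j-1-i)!\,(r-1+i)!}{i!\,(r-1-i)!}\ \partial^{\,r-1-i}\bigl(\partial^{\,i-j}\vartheta_1\cdot\vartheta_2\bigr).
\]
By \eqref{eq:P} this is a nonzero multiple of $[\vartheta_1,\vartheta_2]$. The term with $c_0$ is a multiple of $\partial^{r-1}\vartheta_2$, which a power of $U_p$ kills.

On $\cK/\partial^{k+1}\cK$, the operator $\Phi$ is $A(q)\mapsto c_1A(q^{p^d})$. Here $c_1$ is $p^{d(k+1)}$ times the Frobenius eigenvalue of $\chi^{-1}(r)$, so its complex absolute value is $p^{d(r-1)}$. Since $U_p^d\Phi=c_1$, we have $U_p^{de}(\Phi-1)^e=(c_1-U_p^d)^e$. Put $Q=X^e(c_1-X^d)^e$ with $e$ large. Then $Q(\alpha)\neq0$, and \eqref{eq:killed} gives
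\[
Q(U_p)[\vartheta_1,\vartheta_2]\equiv c_2\,Q(U_p)\,\res(\xi)\pmod{\partial^{k+1}\cK}
\]
for a constant $c_2$.

Applying a diamond operator to the whole construction does not change the left side, since the two nebentypes are inverse. So we may replace $\xi$ by its average under the diamond operators. On classes fixed by them, $\res$ commutes with the $T_v$. By Step 1 there is $\mathbf t$ with $\mathbf t\xi=0$ and $\mathbf tf=f$, and the proposition follows.
\end{proof}

\section{Toric periods on a definite quaternion algebra}

\subsection{Overconvergent forms}

Let $B$ be a definite quaternion algebra over $\Q$ that contains $K$ and is split at $p$. Assume that $f$ has a Jacquet--Langlands transfer $\pi^B$ to $G=B^\times/\Q^\times$, and let $H=K^\times/\Q^\times\subset G$. Write
\[
B=K\oplus K\mathbf j,\qquad \mathbf jx=\bar x\mathbf j,\qquad\mathbf j^2=-\beta,\quad\beta\in\Z_{>0}.
\]

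Fix $B_p\cong M_2(\Q_p)$, acting on $\mathbf P^1$ with coordinate $z$. Over $L$ there is a second coordinate $w$ in which $b=x+y\mathbf j$ acts by $w\mapsto(xw+y)/(\bar x-\beta\bar yw)$. The fixed points of $H$ are $w=0$ and $w=\infty$. We work with sections of $(\Omega^1_{\mathbf P^1})^{1-r}$. Its global sections form the irreducible representation $\mathcal P$ of dimension $k+1$. Put
\[
u_j=w^{j+r-1}(dw)^{1-r},\qquad \delta\bigl(A(w)(dw)^{1-r}\bigr)=[w^{r-1}]A .
\]
Then $t^*u_j=(t/\bar t)^ju_j$ for $t\in H$. For $b=x+y\mathbf j$ with $x\neq0$, we have
\[
b^*u_j=\Nm(b)^{1-r}(xw+y)^{j+r-1}(\bar x-\beta\bar yw)^{r-1-j}(dw)^{1-r},
\]
and therefore
\begin{equation}\label{eq:coefficient}
\Nm(b)^{r-1}\,\delta(b^*u_j)=x^jy^j\,\Nm(x)^{-j}\,P\bigl(\Nm(x),\beta\,\Nm(y)\bigr).
\end{equation}

Let $\mathbf D$ be the disc $|z|\leq1$, and $\mathcal A$ the Banach space of sections over $\mathbf D$. The stabilizer of $\mathbf D$ in $G(\Q_p)$ is the Iwahori subgroup $I$. For a level $U=U^pI$, an \emph{overconvergent form} is a function
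\[
\Psi:G(\Q)\backslash G(\A_f)\to\mathcal A,\qquad \Psi(x\upsilon)=\upsilon_p^*\Psi(x)\quad(\upsilon\in U).
\]
We normalize the Hecke operator $T_n$ by the factor $n^{r-1}$, with $T_p=U_p$. The operator $U_p$ is compact, and its generalized eigenspaces of slope $<k+1$ consist of $\mathcal P$-valued forms \cite{Buz}.

Dually, realize $\pi^B$ on locally constant $\mathcal P^*$-valued functions on $G(\A_f)$. Let $\phi\in\pi^B$ be fixed by $U$ and satisfy $U_p\phi=\alpha\phi$. Then $\phi$ lifts uniquely to an eigenform $\mu$ with values in the dual of $\mathcal A$. Explicitly, with $\gamma_i=\left(\begin{smallmatrix}p&i\\0&1\end{smallmatrix}\right)$,
\begin{equation}\label{eq:mu}
\mu(x\upsilon)(\upsilon_p^*u)=\mu(x)(u),\qquad
p^{r-1}\sum_{i=0}^{p-1}\mu(x\gamma_i)(\gamma_i^*u)=\alpha\,\mu(x)(u),
\end{equation}
and $\mu(x)(x_p^*u)=\langle\phi(x),u\rangle$ for $u\in\mathcal P$. The lifting commutes with the action of $G(\A_f^p)$.

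Let $g\in G(\A_f)$ be such that $g_p\mathbf D$ contains neither fixed point of $H$, and such that $\chi$ is trivial on $H_g=H(\A_f)\cap gUg^{-1}$. Define
\[
\Theta(\phi,g,\chi)=\sum_{t\in H(\Q)\backslash H(\A_f)/H_g}\hat\chi(t)^{-1}\,\mu(tg)(g_p^*u_j).
\]

\subsection{A nonvanishing criterion}

\begin{thm}\label{thm:criterion}
If $\Theta(\phi,g,\chi)\neq0$, then some diagonal class for $(f,\chi)$ is nonzero at $\pp$.
\end{thm}

\begin{proof}
Consider the overconvergent form
\[
\Psi(x)=\sum_{t}\chi(t)^{-1}\sum_{b\in G(\Q),\ bx\in tgU}(bx_p)^*u_j ,
\]
where $t$ runs over the same set as above. Its pairing with $\mu$ is $\Theta(\phi,g,\chi)$. So its component $\Psi_\alpha$ in the generalized eigenspace of $(f,\alpha)$ is nonzero. This component is classical.

\emph{Step 1: a functional.} Fix $g'_p\in G(\Q_p)$ such that $g'_p\mathbf D$ contains both fixed points of $H$. For $g'\in G(\A_f)$ with this component at $p$, we have the continuous functional
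\[
\delta_{g'}(\Psi')=\delta\bigl((g_p'^{-1})^*\Psi'(g')\bigr).
\]
Fix a prime $v_0\nmid pN$ split in $K$, at which $\chi$ is unramified. Choose it so that the group $H_0\cong\Z_{v_0}^\times$ of units in $H(\Q_{v_0})$ has a nontrivial character $\zeta$ of order prime to $p$. We claim that $g'$ can be chosen so that
\[
\Lambda=\int_{H_0}\zeta(s)\,\delta_{sg'}\,ds\qquad\text{satisfies}\qquad\Lambda(\Psi_\alpha)\neq0 .
\]

The function $x\mapsto(x_p^{-1})^*\Psi_\alpha(x)$ is a nonzero vector of $\pi^B$, and $\pi^B_{v_0}$ contains every character of $H_0$. So for some $h\in G(\Q_{v_0})$, the $\zeta$-average $\phi'$ of its translate by $h$ is nonzero. We look for $g'=xh$ with $x_p=g_p'$, $x_{v_0}=1$ and $\delta(\phi'(x))\neq0$.

Suppose there is no such $x$. For each $x$ with these two components, we then have $\delta((b^{-1})^*\phi'(x))=\delta(\phi'(bx))=0$ for all $b\in G(\Q)$ close to $1$ at $p$ and $v_0$. These $b$ are Zariski dense and $\mathcal P$ is irreducible, so $\phi'(x)=0$. Weak approximation now gives $\phi'=0$. This proves the claim.

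\emph{Step 2: the Hecke series of $\Psi$.} Let $\Sigma$ be a finite set of primes, not containing $p$, such that $B$ is split and $U$ is maximal outside $\Sigma\cup\{p\}$. Define a compact open set $\mathcal M=\prod_v\mathcal M_v\subset B\otimes\A_f$ as follows:
\begin{itemize}
\item for $v\in\Sigma$, it is a compact subgroup containing $\Z_v^\times$ with image $U_v$ (shrink $U_v$ if necessary);
\item for $v\notin\Sigma\cup\{p\}$, it is the maximal order defining $U_v$;
\item for $v=p$, it is $\left(\begin{smallmatrix}\Z_p&\Z_p\\p\Z_p&\Z_p^\times\end{smallmatrix}\right)$.
\end{itemize}
Lift $t$, $g$, $g'$ to ideles, and put $\mathcal X=g\mathcal Mg'^{-1}$ and $n_0=|\Nm(gg'^{-1})|^{-1}$. We may multiply the lift of $g$ by a positive integer, so as to make all exponents of $q$ below integral. By the definition of $T_n$, up to a nonzero constant,
\begin{equation}\label{eq:series}
\sum_{(n,\Sigma)=1}\delta_{g'}(T_n\Psi)\,q^{nn_0}
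=\sum_t\chi(t)^{-1}\sum_{b\in B\cap t\mathcal X}\bigl(\Nm(b)|t|\bigr)^{r-1}\delta(b^*u_j)\,q^{\Nm(b)|t|}.
\end{equation}

Every element $x+y\mathbf j$ of $\mathcal X_p$, invertible or not, maps both fixed points of $H$ into $g_p\mathbf D$. Their images are $y/\bar x$ and $-x/\beta\bar y$, and neither is $0$ or $\infty$. So $x$ and $y$ are invertible in $K\otimes\Q_p$. Hence the characteristic function of $\mathcal X$ is a finite sum of products $\varphi_1(x)\varphi_2(y)$ of Schwartz functions on $\A_{K,f}$ whose supports at $p$ consist of invertible elements.

For such a function $\varphi$, put
\[
\theta_\varphi(t)=\sum_{x\in K}\varphi(t^{-1}x)\,x^jq^{\Nm(x)|t|}.
\]
Since $\theta_\varphi(xt)=x^j\theta_\varphi(t)$ for $x\in K^\times$, we have a finite expansion $\theta_\varphi(t)=\sum_\psi\psi(t)\theta_{\varphi,\psi}$ over Hecke characters of infinity type $(-j,0)$. Unfolding shows that $\theta_{\varphi,\psi}$ is a multiple of $\int\varphi(t)\psi(t)q^{1/|t|}\,d^\times t$. By Tate's local theory, it is a linear combination of forms $\theta_\psi(q^e)$. By the support condition, it is killed by a power of $U_p$.

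By \eqref{eq:coefficient}, the right side of \eqref{eq:series} is the sum, over the pairs $(\varphi_1,\varphi_2)$, of
\[
\sum_t\chi(t)^{-1}|t|^j\,\bigl[\theta_{\varphi_1}(t),\theta_{\varphi_2}(t)(q^\beta)\bigr]
=\mathrm{const}\cdot\sum_{\psi_1\psi_2=\chi\mathbf N^j}\bigl[\theta_{\varphi_1,\psi_1},\theta_{\varphi_2,\psi_2}(q^\beta)\bigr].
\]
Replacing $g'$ by $sg'$, with $s$ a unit at $v_0$, replaces $\varphi_1(x)\varphi_2(y)$ by $\varphi_1(xs)\varphi_2(y\bar s)$. This multiplies the term indexed by $(\psi_1,\psi_2)$ by $(\psi_1\psi_2^\cc)(s)^{-1}=(\psi_1^\cc/\psi_1)(s)$. So averaging against $\zeta$ keeps only pairs that satisfy \eqref{eq:aux}. We have shown that
\[
\mathcal F=\sum_{(n,\Sigma)=1}\Lambda(T_n\Psi)\,q^{nn_0}
\]
is a finite sum of brackets $[\vartheta_1,\vartheta_2]$ as in Proposition~\ref{prop:ERL}, for pairs satisfying \eqref{eq:aux}. Take a common level $M$ for them, divisible by $n_0$ and by the primes in $\Sigma$.

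\emph{Step 3: conclusion.} Suppose that all diagonal classes vanish at $\pp$. By Proposition~\ref{prop:ERL}, we have $Q(U_p)\mathbf t\mathcal F\in\partial^{k+1}\cK$ with $Q(\alpha)\neq0$ and $\mathbf tf=f$. We may also assume that $\mathbf t$ kills the other Hecke eigensystems in the generalized $\alpha$-eigenspace of $U_p$. Elements of $\cK$ have bounded coefficients, so the coefficient of $q^{n_0p^s}$ satisfies
\[
\Lambda\bigl(U_p^s\,Q(U_p)\,\mathbf t\Psi\bigr)=O(p^{(k+1)s})\qquad(s\to\infty).
\]

By the slope decomposition, the left side is an exponential polynomial in $s$, involving the eigenvalues of slope at most $v_p(\alpha)$, plus a term that is $o(\alpha^s)$. As $v_p(\alpha)<k+1$, this exponential polynomial vanishes. In particular $\Lambda(U_p^sQ(U_p)\Psi_\alpha)=0$ for all $s$. Since $Q(\alpha)\neq0$, it follows that $\Lambda(\Psi_\alpha)=0$, contrary to Step 1.
\end{proof}

\section{Nonvanishing of the periods}

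\subsection{Test vectors}\label{subsec:test}

We recall the theorem of Tunnell and Saito \cite{Tun,Sai}. At each place $v$ there is exactly one quaternion algebra $B_v$ such that the transfer of the local component of $f$ to $B_v^\times$ has a nonzero $(K_v^\times,\chi_v)$-equivariant functional. The sign $\epsilon(f,\chi)$ is $(-1)$ to the number of $v$ with $B_v$ nonsplit. The algebra $B_v$ is split if $v$ splits in $K$, if $v\nmid N$, or if $\chi_v$ is sufficiently ramified. It is also split at infinity, because $j\geq r$.

So if $\epsilon(f,\chi)=-1$, the finite $B_v$ are the completions of a definite algebra $B$, and $B$ is split at $p$. Let $H_v^0$ be the maximal compact subgroup of $H(\Q_v)$. Each $\pi^B_v$ contains a nonzero vector on which $H_v^0$ acts by $\chi_v$.

Fix a prime $\ell$, possibly equal to $p$. Consider the characters $\chi=\chi_0\nu$, where $\chi_0$ is fixed and $\nu$ runs over the finite order characters of the anticyclotomic $\Z_\ell$-extension. Each $\nu$ is trivial on $H_v^0$ for $v\neq\ell$. Hence the sign and the local algebras are constant for $\nu$ of large order, and $B_\ell$ is then split. We assume that this sign is $-1$, and choose $\phi=\otimes\phi_v\in\pi^B$ as follows:
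\begin{itemize}
\item for $v\nmid p\ell$, the group $H_v^0$ acts on $\phi_v$ by $\chi_0$;
\item $\phi_p$ is fixed by $I$, with $U_p$-eigenvalue $\alpha$;
\item if $\ell\neq p$, then $\phi_\ell$ is the newvector.
\end{itemize}

For $v\in\{p,\ell\}$, choose $h_v\in G(\Q_v)$ such that $h_v(0)\in\mathbf P^1(\Q_v)$ is not fixed by $H$, and put
\[
y_{v,n}=h_v\begin{pmatrix}v^n&0\\0&1\end{pmatrix},\qquad H_{v,n}=H(\Q_v)\cap y_{v,n}U_vy_{v,n}^{-1}.
\]
Normalize a generator $J$ of $\mathrm{Lie}\,H(\Q_v)$ so that $h_v^{-1}Jh_v$ has upper right entry $1$. For large $n$ we have $H_{v,n}=\exp(v^n\Z_vJ)$, and this group acts simply transitively on the disc $y_{v,n}\Z_v$. Moreover
\begin{equation}\label{eq:unip}
y_{v,n}^{-1}\exp(v^nxJ)\,y_{v,n}\longrightarrow \mathbf n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix}\qquad(n\to\infty).
\end{equation}

Write $y_n=y_{\ell,n}$ and $H_n=H_{\ell,n}$. If $\ell=p$, put $g_n=y_n$. If $\ell\neq p$, put $g_n=g_py_n$, where $g_p=y_{p,n_1}$ for a fixed large $n_1$. Let $n(\nu)$ be the least $n$ with $\nu(H_n)=1$. It tends to infinity with the order of $\nu$.

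\subsection{Anticyclotomic towers}

Let $\mathrm{nr}:G(\Q)\backslash G(\A_f)\to\Q_{>0}^\times\backslash\A_f^\times/\A_f^{\times2}$ be the reduced norm. We use the following case of \cite[Cor.~2.10]{CV}.

\begin{thm}[Cornut--Vatsal]\label{thm:CV}
Let $\sigma_1,\dots,\sigma_e\in H(\A_f)$ be pairwise distinct modulo $H(\Q)H(\A_f^\ell)$, and let $U'\subset G(\A_f)$ be open and compact. For all large $n$, the set
\[
\{(t\sigma_iy_n)_i:\ t\in H(\A_f)\}\subset\bigl(G(\Q)\backslash G(\A_f)/U'\bigr)^e
\]
is the full preimage of its image under the componentwise reduced norm.
\end{thm}

\begin{prop}\label{prop:tower}
We have $\Theta(\phi,g_{n(\nu)},\chi_0\nu)\neq0$ for all but finitely many $\nu$.
\end{prop}

\begin{proof}
Suppose that the period vanishes for infinitely many $\nu$, and write $n=n(\nu)$.

\emph{Step 1: shortening the sum.} Let $\mathcal G$ be the quotient of $H(\Q)\backslash H(\A_f)$ by the part of $H_{g_n}$ away from $\ell$, which is independent of $n$. Then $\mathcal G\cong\Delta\times\Z_\ell$ with $\Delta$ finite. Let $\Delta_0\subset\Delta$ be the image of $\prod_{v\neq\ell}H_v^0$, and let $\sigma_1,\dots,\sigma_e$ represent $\Delta/\Delta_0$.

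These elements satisfy the hypothesis of Theorem~\ref{thm:CV}. Indeed, suppose that $t\in H(\A_f^\ell)$ has finite order in $\mathcal G$. A power of $t$ is then the product of an element of $H(\Q)$ and an element of $\prod_{v\neq\ell}H_v^0$. The rational factor is trivial at $\ell$, hence trivial. So $t\in\prod_{v\neq\ell}H_v^0$.

Take $L$ to be a field of definition of $\mu$ and $\hat\chi_0$. Choose $m\geq2$ with $1+\ell^m\Z_\ell\subset\Gal(L(\mu_{\ell^\infty})/L)$. The period also vanishes for the conjugates of $\nu$ under this subgroup. These are the twists of $\nu$ by all the characters of $\mathcal G/\Delta H_{n-m}$. So the partial sum over each coset of $\Delta H_{n-m}$ vanishes.

The map $x\mapsto\nu^{-1}(\exp(\ell^nxJ))$ is a faithful character $\omega$ of $\ell^{-m}\Z_\ell/\Z_\ell$. Passing to a subsequence, we fix $\omega$ and the parity of $n$. Define a continuous function on $G(\Q)\backslash G(\A_f)$ by
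\[
W(x)=\begin{cases}
\mu(x)\bigl((dz)^{1-r}\bigr)&\text{if }\ell=p,\\[2pt]
\sum_{t\in H_p^0/H_{p,n_1}}\chi_0(t)^{-1}\,\mu(xtg_p)\bigl((tg_p)^*u_j\bigr)&\text{if }\ell\neq p,
\end{cases}
\]
and put $W_\omega(x)=\sum_{x'}\omega(x')W(x\mathbf n(x'))$, with $x'$ running over $\ell^{-m}\Z_\ell/\Z_\ell$.

If $\ell=p$, then $p^{n(r-1)}y_n^*u_j$ converges in $\mathcal A$ to a nonzero multiple of $(dz)^{1-r}$. In both cases, \eqref{eq:unip} turns the vanishing of the partial sums into
\[
\sum_{i=1}^e\hat\chi_0(\sigma_i)^{-1}\,W_\omega(t\sigma_iy_n)\longrightarrow0,\qquad\text{uniformly in }t\in H(\A_f).
\]

\emph{Step 2: $W_\omega=0$.} The class $\mathrm{nr}(y_n)$ is constant along our subsequence. By Theorem~\ref{thm:CV} and continuity,
\[
\sum_i\hat\chi_0(\sigma_i)^{-1}W_\omega(x_i)=0
\]
whenever $\mathrm{nr}(x_i)=\mathrm{nr}(t\sigma_iy_n)$ for some $t$ and all $i$. Varying $x_1$ alone, we see that $W_\omega$ factors through $\mathrm{nr}$ on the set
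\[
X_1=\{x:\ \epsilon_K(\mathrm{nr}(x))=\epsilon_K(\mathrm{nr}(y_n))\}.
\]

For almost all $v$ we have $T_vW_\omega=a_vW_\omega$. If $v$ splits in $K$, then $T_v$ preserves $X_1$. On functions of the norm its eigenvalues are $\pm(v+1)v^{r-1}$, which differ from $a_v$. So $W_\omega$ vanishes on $X_1$. If $v$ is inert, then $T_v$ exchanges $X_1$ with its complement, and hence $a_vW_\omega=0$. Since $f$ has no CM by $K$, we conclude that $W_\omega=0$.

\emph{Step 3: $W_\omega\neq0$.} The Kirillov function of $\phi_\ell$ does not vanish anywhere on $\Z_\ell^\times$. So the vector $\phi_\omega=\sum_{x'}\omega(x')\mathbf n(x')\phi$ is nonzero.

If $\ell=p$, then $W_\omega(x)=\langle\phi_\omega(x),(x_p^{-1})^*(dz)^{1-r}\rangle$. This is not identically zero, because $\phi_\omega$ is locally constant and $\mathcal P$ is irreducible.

If $\ell\neq p$, let $W_\omega[u]$ be defined like $W_\omega$, with $u_j$ replaced by $u\in L[w](dw)^{1-r}$. By \eqref{eq:mu}, applying an element of $\mathrm{Lie}\,G(\Q_p)$ to $u$ amounts to differentiating $W_\omega[u]$ on the right. So the space of $u$ with $W_\omega[u]=0$ is stable under $\mathrm{Lie}\,G\otimes L$, which contains $d/dw$. If this space contained $u_j$, it would therefore contain $\mathcal P$. This would force
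\[
\sum_{t\in H_p^0/H_{p,n_1}}\chi_0(t)^{-1}\,tg_p\phi_p=0 .
\]
But $\pi_p^B$ is an irreducible principal series. In a suitable induced model, $\phi_p$ is supported on $\Z_p\subset\mathbf P^1(\Q_p)$. The terms of the sum then have the disjoint supports $tg_p\Z_p$, so the sum is nonzero. This contradicts Step 2.
\end{proof}

\subsection{Proof of Theorem~\ref{thmB}}

A family of type (I) is covered by finitely many sets $\{\chi_0\nu\}$. So the assertion follows from Proposition~\ref{prop:tower} and Theorem~\ref{thm:criterion}.

For a family of type (II), take $\ell=p$ in \S\ref{subsec:test}. The avatars $\hat\chi$ fall into finitely many cosets under the group of continuous characters of the anticyclotomic $\Z_p$-extension. Fix such a coset, and a member $\chi_0$ of sign $-1$. The other members agree with $\chi_0$ on $H_v^0$ for $v\neq p$, so the same $B$, $\phi$ and $\mathcal G$ serve for all of them.

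The characters $\xi$ of $\mathcal G$ that agree with $\hat\chi_0^{-1}$ on $\Delta$ form an open disc $\mathcal W$. For $z\in\Z_p$, let $t_z\in H_n$ be the element taking $y_n(0)$ to $y_n(z)$. With $u_0=w^{r-1}(dw)^{1-r}$, which is fixed by $H$, put
\[
\mathscr L(\xi)=\Bigl(\frac{p^{r-1}}\alpha\Bigr)^n\sum_{t\in\mathcal G/H_n}\xi(t)\,\mu(ty_n)\bigl(\xi(t_z)\cdot y_n^*u_0\bigr).
\]
On any closed subdisc of $\mathcal W$, the function $z\mapsto\xi(t_z)$ is analytic on $\mathbf D$ for large $n$, and $\mathscr L$ is analytic in $\xi$. The cosets $y_n\gamma_iI$ are the translates of $y_{n+1}I$ by $H_n/H_{n+1}$. So \eqref{eq:mu} shows that $\mathscr L$ is independent of $n$. It is thus an analytic function on $\mathcal W$.

For $\xi=\hat\chi^{-1}$ we have $\xi(t_z)=(w(y_nz)/w_0)^j$, where $w_0=w(h_p(0))$. Hence $\mathscr L(\hat\chi^{-1})$ is a nonzero multiple of $\Theta(\phi,y_n,\chi)$, for every large $n$ with $\chi(H_n)=1$. By Proposition~\ref{prop:tower}, $\mathscr L$ is not identically zero.

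The avatars of the characters of conductor dividing $c$ all take values in one finite extension of $\Q_p$. So those in our coset lie in a closed subdisc of $\mathcal W$, where $\mathscr L$ has finitely many zeros. Theorem~\ref{thm:criterion} completes the proof. \qed

\subsection{Proof of Corollary~\ref{corC}}

Part (i) is the combination of Theorems~\ref{thmA} and~\ref{thmB}.

For (ii), let $\nu$ be a finite order character of the anticyclotomic $\Z_p$-extension, and put $V_\nu=V_{f,\chi\nu}$. Its sign is again $-1$, because $p\nmid N$. Since $p$ splits and $j\geq r$, the Hodge--Tate weights give $H^1_f(K_\pp,V_\nu)=H^1(K_\pp,V_\nu)$ and $H^1_f(K_{\bar\pp},V_\nu)=0$. So $\Sel(K,V_\nu)$ is the $H^1$ of the mapping fibre of
\[
R\Gamma(G_{K,\Sigma},V_\nu)\to R\Gamma(K_{\bar\pp},V_\nu),
\]
where $\Sigma$ is a fixed finite set of places containing the bad ones and those above $p$.

These mapping fibres are specializations of one perfect complex over the Iwasawa algebra with $p$ inverted. By Theorem~\ref{thmB}, their $H^1$ is nonzero at infinitely many points of this one-dimensional domain. By upper semicontinuity it is nonzero at every point, and in particular at $\nu=1$. \qed

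\end{document}
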